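\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\pa{\partial}
\def\eps{\varepsilon}
\def\om{\omega}
\def\Om{\Omega}
\def\HH{\mathbb H}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cM{\mathcal M}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cW{\mathcal W}
\def\zz{\langle z\rangle}
\def\qq{\langle q\rangle}
\def\jt{\langle t\rangle}
\def\adv{\operatorname{adv}}
\def\ret{\operatorname{ret}}
\def\dv{\operatorname{div}}
\def\inn{\mathrm{in}}
\def\out{\mathrm{out}}

\begin{document}

\title[Scattering operator for massive Maxwell-Klein-Gordon]{The scattering operator and soft photon theorems for massive Maxwell-Klein-Gordon equations}
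\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the scattering operator of the massive Maxwell-Klein-Gordon system on $\mathbb R^{3+1}$ and determine the low frequency behavior of the radiation emitted in a collision. Earlier scattering results for this system concern small scalar fields and one direction of time. We show that every smooth scattering state, of any size and charge, is attained by exactly one global solution, and that the wave operators are homeomorphisms onto open sets of Cauchy data. In particular every solution that scatters is nonlinearly stable, however large it is. The scattering operator is a homeomorphism between open sets which contain all source-free Maxwell fields and all real Klein-Gordon waves. For every state in its domain with short range incoming radiation, we prove the memory formula and show that the radiated field has $u^{-2}$ tails at both ends of null infinity. Their coefficients are explicit, generically nonzero, and depend only on the asymptotic velocity distributions. These are the classical forms of Weinberg's soft photon theorem and of the logarithmic soft photon theorem.
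\end{abstract}

\maketitle

\section{Introduction}
We study the scattering problem, from past infinity to future infinity, for the massive Maxwell-Klein-Gordon (mMKG) system
\begin{equation}\label{mkg}
\pa^\nu F_{\mu\nu}=J_\mu:=\Im(\phi\,\overline{D_\mu\phi}),\qquad P_A\phi:=D^\mu D_\mu\phi-\phi=0 .
\end{equation}
Here $A$ is a real $1$-form on $\mathbb R^{3+1}$, $F=dA$, $D=\pa+iA$, and $\phi$ is complex. The metric is $\mathrm{diag}(-1,1,1,1)$, and a dot denotes the corresponding product. If $(A,\phi)$ is a solution, so is $(A-d\psi,e^{i\psi}\phi)$. We identify the two when $\psi$ vanishes at the origin. In the Lorenz gauge $\pa\cdot A=0$, the equations take the reduced form
\begin{equation}\label{red}
-\Box A=J,\qquad (\Box-1)\phi+2iA\cdot\pa\phi-(A\cdot A)\phi=0 .
\end{equation}

Solutions of any size are global, by the works of Eardley-Moncrief \cite{EM}, Klainerman-Machedon \cite{KM} and Selberg-Tesfahun \cite{ST}. Decay was proved for small data by Psarelli \cite{Ps} and Klainerman-Wang-Yang \cite{KWY}, and for a small scalar field with a large Maxwell field by Fang-Wang-Yang \cite{FWY}. Chen \cite{Ch}, whose work is our starting point, found the asymptotic profile of small solutions. It consists of two amplitudes $a_\pm$ at timelike infinity, a logarithmic phase, and a radiation field. He also constructed a solution for each small profile obeying a compatibility condition.

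These results do not yet describe a collision. The backward theorem in \cite{Ch} needs more decay than the forward theorem provides, and it has no uniqueness statement. Moreover, charges coming in from the past produce in general an $r^{-2}$ tail at spacelike infinity that is not spherically symmetric, and such tails are excluded in \cite{KWY,FWY,Ch}. We address two questions.
\begin{enumerate}
\item \textit{The scattering operator}. Do the scattering data parametrize the scattering solutions, whatever their size? Is there a continuous invertible map from incoming to outgoing states?
\item \textit{Soft radiation}. What can be said about the emitted radiation from the incoming and outgoing states alone?
\end{enumerate}

\subsection{Main results}
We write $z=(t,x)$, $r=|x|$, $q=r-t$ and $\zz=(1+t^2+r^2)^{1/2}$. Inside the future light cone $z=\tau p$, where $\tau>0$ and $p$ lies on the unit hyperboloid $\HH=\{p\cdot p=-1,\ p^0>0\}$, with measure $dp$ and distance $d(p,p')$. The letter $Z$ stands for any of the vector fields $\pa_\mu$ and $\Om_{\mu\nu}=z_\mu\pa_\nu-z_\nu\pa_\mu$. Every estimate containing $\eps$ is meant for all $\eps>0$, with a constant depending on $\eps$.

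\smallskip
\textit{Cauchy data.} Let $\Sigma^s$ be the Fr\'echet space of functions on $\mathbb R^3$ with $|\pa^\alpha f|\lesssim\langle x\rangle^{s-|\alpha|+\eps}$ for all $\alpha$. Let $\cC$ be the set of $(\phi_0,\phi_1,E,H)$ with
\[
\phi_0,\phi_1\in\cS(\mathbb R^3),\qquad E,H\in\Sigma^{-2},\qquad \dv E=\Im(\phi_0\overline{\phi_1}),\qquad \dv H=0 ,
\]
with the induced topology. These are the values at $t=0$ of $\phi$, $D_0\phi$, $F_{0i}$ and the magnetic field, in a gauge with $x^iA_i|_{t=0}=0$. A Lorenz gauge is \emph{admissible} if $(A,\pa_tA)|_{t=0}\in\Sigma^{-1}\times\Sigma^{-2}$.

\smallskip
\textit{Scattering data.} Let $\cF$ be the space of source-free Maxwell fields with Cauchy data in $\Sigma^{-2}$. Let $\cS(\HH)$ be the space of Schwartz functions of $(p^1,p^2,p^3)$. The space of scattering data is
\[
\cD=\{(a_+,a_-,G)\}=\cS(\HH)\times\cS(\HH)\times\cF .
\]
There is no compatibility condition. To such data we associate
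\begin{equation}\label{defW}
\rho=|a_+|^2-|a_-|^2,\qquad \eta=|a_+|^2+|a_-|^2,\qquad W(p)=\frac1{4\pi}\int_\HH\coth d(p,p')\,\rho(p')\,dp',
\end{equation}
\begin{equation}\label{profile}
\phi^\flat=\chi(\tau)\tau^{-\frac32}e^{iW\ln\tau}\big(e^{i\tau}a_++e^{-i\tau}a_-\big),\qquad A^G_\mu(z)=\int_0^1 s\,z^\nu G_{\nu\mu}(sz)\,ds .
\end{equation}
The smooth cutoff $\chi$ is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and $\chi(\tau)$ is extended by zero outside the future cone.

Let $\mathcal V=\{t>r,\ \tau\ge1\}$. Put $\beta=\tau/t$ on $\mathcal V$ and $\beta=\zz^{-1}$ elsewhere. We use two classes of smooth functions on $\{t\ge0\}$:
\[
\cA^s:\ |Z^I\psi|\lesssim\zz^{s+\eps}\ \text{ for all }I,\qquad\quad \cM^s:\ |Z^I\psi|\lesssim\zz^{s+\eps}\beta^m\ \text{ for all }I,m .
\]
Let $\adv f$ and $\ret f$ be the advanced and retarded solutions of $-\Box v=f$. A solution \emph{scatters in the future} to $(a_+,a_-,G)$ if, in some gauge,
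\begin{equation}\label{scat}
A\in\cA^{-1},\qquad \phi-\phi^\flat\in\cM^{-5/2},\qquad A=A^G+\adv J\qquad\text{on }\{t\ge0\}.
\end{equation}

\begin{thm}[Asymptotics and stability]\label{T1}
There is an absolute constant $\delta_0>0$ with the following property. A solution with data in $\cC$ scatters in the future if and only if, in an admissible gauge and for some $M<\infty$,
\begin{equation}\label{crit}
\sum_{|I|\le50}|Z^IA|\le M\zz^{-1+\delta_0},\qquad |F|\le M\zz^{-\frac34}\qq^{-\frac34},\qquad t\ge0 .
\end{equation}
Its scattering data are then unique. The set $\cC_+$ of Cauchy data of such solutions is open in $\cC$.
\end{thm}

\begin{thm}[Scattering from infinity]\label{T2}
For every $\mathbf d\in\cD$ there is exactly one element $\cW_+\mathbf d\in\cC$ whose solution scatters in the future to $\mathbf d$. The wave operator $\cW_+\colon\cD\to\cC_+$ is a homeomorphism.
\end{thm}

The reflection $(A,\phi)(z)\mapsto(A(-z),\overline{\phi(-z)})$ preserves \eqref{mkg} and sends $J(z)$ to $J(-z)$. A solution \emph{scatters in the past} to $(a_+,a_-,G)$ if its reflection scatters in the future to $(\overline{a_+},\overline{a_-},-G(-\,\cdot))$. In that case $A=A^G+\ret J$. This defines $\cW_-\colon\cD\to\cC_-$.

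\begin{cor}[The scattering operator]\label{T3}
The map $\mathbf S=\cW_+^{-1}\cW_-$ is a homeomorphism between the open subsets $\cD^\inn=\cW_-^{-1}(\cC_+\cap\cC_-)$ and $\cD^\out=\cW_+^{-1}(\cC_+\cap\cC_-)$ of $\cD$. Both contain a neighborhood of every state $(0,0,G)$ and of every state $(a,\bar a,0)$, in particular a neighborhood of zero.
\end{cor}

We turn to the radiation. We call $G\in\cF$ \emph{short range}, with exponent $\gamma\in(0,1)$, if
\[
|\pa^\alpha G|\lesssim\langle|t|-r\rangle^{-2-\gamma-|\alpha|}\qquad\text{for }|t|>r\text{ and all }\alpha .
\]
This includes $G=0$ and all fields with Schwartz data. Fix orthogonal unit vectors $\om,e\in\mathbb R^3$, the direction and the polarization. On $\HH$ put $\nu=p^0-\om_ip^i$ and $h=e_ip^i/\nu$, and define
\begin{equation}\label{MT}
\mathsf M=\frac1{4\pi}\int_\HH\rho\,h\,dp,\qquad
\mathsf T=\frac1{16\pi^2}\int_\HH\int_\HH\eta(p)\rho(p')\,\nu(p')\,\frac{h(p')-h(p)}{\sinh^3d(p,p')}\,dp\,dp' .
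\end{equation}
The superscripts ``in'' and ``out'' refer to $\mathbf d$ and $\mathbf S\mathbf d$.

\begin{thm}[Soft photon theorems]\label{T4}
Let $\mathbf d\in\cD^\inn$. The radiated field
\[
\cE(u)=\lim_{r\to\infty}r\,e^i(F-G^\inn)_{0i}(u+r,r\om)
\]
exists, is integrable in $u$, and satisfies the memory formula
\begin{equation}\label{memory}
\int_{\mathbb R}\cE(u)\,du=\mathsf M^\out-\mathsf M^\inn .
\end{equation}
If $G^\inn$ is short range with exponent $\gamma$, then so is $G^\out$, and
\begin{equation}\label{tails}
\cE(u)=-\frac{\mathsf T^\out}{u^2}+O(u^{-2-\gamma+\eps})\ \ (u\to+\infty),\qquad
\cE(u)=\frac{\mathsf T^\inn}{u^2}+O(|u|^{-2-\gamma+\eps})\ \ (u\to-\infty).
\end{equation}
Consequently, as $\xi\to0$,
\begin{equation}\label{soft}
\int_{\mathbb R}e^{i\xi u}\cE(u)\,du=\mathsf M^\out-\mathsf M^\inn+i\xi\ln|\xi|\,(\mathsf T^\out+\mathsf T^\inn)+O(|\xi|).
\end{equation}
The short range states are dense in $\cD^\inn$, and $\mathsf T^\inn\mathsf T^\out\ne0$ on an open dense subset of $\cD^\inn$.
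\end{thm}

\begin{remark}
The coefficients \eqref{MT} involve only $|a_\pm|^2$. The phases of $a_\pm$ enter the current at the same power of $\tau$ as the term responsible for $\mathsf T$, but their contribution cancels. Since $\mathsf T^\inn$ depends only on the incoming amplitudes, even a generic small collision without incoming radiation emits a field that decays no faster than $u^{-2}$.
\end{remark}

\begin{remark}
There is no smallness assumption in Theorems \ref{T1}, \ref{T2} and \ref{T4}. We do not prove that every large solution scatters, that is, $\cC_+=\cC$. By Theorem \ref{T1} this open problem is equivalent to the a priori bound \eqref{crit}. We work with smooth, rapidly decaying scalar data, whereas \cite{Ch} needs only finitely many derivatives and weights.
\end{remark}

\subsection{Related works}
For the massless system, asymptotics and scattering from infinity are studied in \cite{CKL,He,DMWY}, the last for large scattering data. For wave-Klein-Gordon models with small data see \cite{Ou,CL}. Flato-Simon-Taflin \cite{FST} proved small data asymptotic completeness for the Maxwell-Dirac equations; see also \cite{HIS}, and \cite{Bo} for a Dirac-wave system. Ginibre-Velo \cite{GV} constructed wave operators for the Maxwell-Schr\"odinger system with no size restriction.

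The closest analogues of Theorems \ref{T1} and \ref{T2} and Corollary \ref{T3} are in kinetic theory. The small data scattering map for the Vlasov-Poisson system is due to Flynn-Ouyang-Pausader-Widmayer \cite{FOPW}, and Bigorgne \cite{Bi2} showed that its wave operators are homeomorphisms between open sets. Bigorgne \cite{Bi1} also constructed a scattering map for the Vlasov-Maxwell system with a small distribution function, and identified a memory effect there.

Formula \eqref{memory} is the classical form of Weinberg's theorem \cite{We}; see \cite{BG,Her}. The logarithmic term was discovered by Laddha, Sahoo and Sen \cite{LS,SS}, and $\mathsf T$ is the continuum version of the point particle coefficient of Saha-Sahoo-Sen \cite{SSS}. Campiglia-Laddha \cite{CaL} discuss it for massive fields by formal expansions. These derivations take the existence and the asymptotic form of the scattering process as given. Theorem \ref{T4} proves the formulas for solutions of \eqref{mkg}. The splitting $A=A^G+\adv J$ goes back to Yang-Feldman \cite{YF}. The use of a radial gauge at timelike infinity, and the null plane integrals of Section \ref{S6}, appear in the work of Herdegen; see \cite{Her}.

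\subsection{Idea of proof}
\subsubsection{Asymptotics}
Two features of the system take the place of smallness. First, the conformal energy estimate bounds $Z^kA$ in terms of the energy of $Z^{k-1}\phi$. The commuted equations are therefore triangular, and a large constant $M$ does not affect growth rates. From $|Z^IA|\le M\zz^{-1+\delta}$ we obtain the expected decay of $\phi$ up to a loss $\zz^{C\delta}$, with $C$ independent of $M$.

Second, conservation of charge removes this loss. The components of $J$ tangent to the hyperboloids gain a power of $\tau$, and $\pa\cdot J=0$ then gives the sharp bound for the normal component. The resulting estimate for $A$ is better than the assumed one by a power of $\zz$, which beats any constant at late times.

\subsubsection{Scattering from infinity}
A perturbation of size $\tau^{s}$ in $A$ changes $\tau^{3/2}\phi$ by $\tau^{s+1}$. A direct estimate of the current returns a perturbation of size $\tau^s$ in $A$, with no gain. The conservation law improves this to $\tau^{s-1}$, at the cost of derivatives. By iteration we solve the equations modulo Schwartz functions. The linearized flow grows only polynomially, so the remaining error can be removed.

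\subsubsection{Radiation}
The radiated potential is the integral of $J$ over a null hyperplane. We expand $J$ to order $\tau^{-4}$. The oscillating terms are negligible, and the terms homogeneous of degree $-4$ integrate to zero. What survives comes from the logarithmic drift of the charges in their own Coulomb field.

\section{Notations, Preliminaries}
\subsection{Vector fields}
We put $|\psi|_k=\sum_{|I|\le k}|Z^I\psi|$, acting on Cartesian components for tensors. Lie derivatives $\mathcal L_Z$ give an equivalent quantity. We write $(z\wedge j)_{\mu\nu}=z_\mu j_\nu-z_\nu j_\mu$. With $S=z\cdot\pa$ and $\triangle_\HH=\sum_i\Om_{0i}^2-\sum_{i<j}\Om_{ij}^2$, we have
\begin{equation}\label{frame}
\pa_\mu=-p_\mu\pa_\tau+\tau^{-1}p^\nu\Om_{\mu\nu},\qquad (z\cdot z)\Box=S^2+2S-\triangle_\HH .
\end{equation}
The second identity holds on all of $\mathbb R^{3+1}$. Let $D_\tau=\pa_\tau+ip\cdot A$, and let $\triangle_A$ be $\triangle_\HH$ with $\Om_{\mu\nu}$ replaced by $\Om_{\mu\nu}+i(z\wedge A)_{\mu\nu}$. For any $A$ and $\psi$,
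\begin{equation}\label{ode}
(D_\tau^2+1)(\tau^{\frac32}\psi)=\tau^{-\frac12}(\triangle_A+\tfrac34)\psi-\tau^{\frac32}P_A\psi .
\end{equation}

\subsection{Function classes}
We write $\cS$ for the Schwartz class on $\{t\ge0\}$, which equals $\bigcap_s\cA^s=\bigcap_s\cM^s$. On $\mathcal V$ we have $\zz\approx\tau p^0$ and $\beta=1/p^0$. By \eqref{frame}, the bounds defining $\cM^s$ are equivalent there to
\[
|\pa_\tau^j\Om^I\psi|\lesssim\tau^{s+\eps}(p^0)^{-m}\qquad\text{for all }j,I,m .
\]
A function on $\mathcal V$ with these bounds is in $\cM^s$ after multiplication by $\chi(\tau)$, and $(1-\chi(\tau))\cM^s\subset\cS$. Modulo $\cS$ we may therefore work on $\mathcal V$ only. We write $\cT^s$ for the functions on $\mathcal V$ with $|\pa_\tau^j\Om^I\psi|\lesssim\tau^{s+\eps}(p^0)^{C}$, where $C=C(j,I)$. On $\mathcal V$ we have $\cA^s\subset\cT^s$ and $\cT^s\cM^{s'}\subset\cM^{s+s'}$. If $\theta\in\cT^0$ is real, then $e^{i\theta}\in\cT^0$.

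Given $f_n\in\cA^{s-n}$, $n\ge0$, the series $f=\sum\chi(|z|/R_n)f_n$ satisfies $f-\sum_{n<N}f_n\in\cA^{s-N}$ for all $N$, provided that $R_n\to\infty$ fast enough. The same holds in $\cM^s$. In this Borel summation the $R_n$ can be chosen uniformly when each $f_n$ ranges over a bounded set.

By the Arzel\`a-Ascoli theorem and the $\eps$ in the definition of $\Sigma^s$, bounded subsets of $\Sigma^s$, $\cC$ and $\cD$ are relatively compact.

\subsection{The wave equation}
For dyadic $R\ge1$, let $N_R(z)$ be the part of the backward light cone from $z$ on which $t'\ge0$ and $R\le\langle z'\rangle<2R$. It carries the measure $dy$, where $z'=(t',y)$.

\begin{lem}\label{wave}
The following hold on $\{t\ge0\}$.
\begin{enumerate}
\item[(i)] A free wave with data in $\Sigma^{-1-a}\times\Sigma^{-2-a}$, $a\in\{0,1\}$, satisfies $|v|_k\lesssim\zz^{-1+\eps}\qq^{-a}$.
\item[(ii)] If $-\Box v=f$ with zero data at $t=0$, then
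\begin{equation}\label{kirch}
|v(z)|\lesssim\zz^{-1}\sum_{\qq\lesssim R\lesssim\zz}R^{\frac32}\|f\|_{L^2(N_R(z))},
\end{equation}
\begin{equation}\label{conf}
\big\||v|_1(t)\big\|_{L^2}\lesssim\int_0^t\|\zz f(s)\|_{L^2}\,ds .
\end{equation}
\item[(iii)] If $s<-2$, then $\adv$ maps $\cA^s$ to $\cA^{s+2}$ and commutes with $Z$.
\item[(iv)] If $v$ obeys the bounds of $\cA^{-1}$ on a slab $t_0\le t\le t_0+1$ and $\Box v$ is Schwartz there, then $(v,\pa_tv)|_{t=t_0}\in\Sigma^{-1}\times\Sigma^{-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The fields $Z$ preserve the class of data. The mean of $\langle y\rangle^{-b}$ over $|y-x|=t$ is $O(\zz^{-b})$ for $b<2$ and $O(\zz^{-2}\qq^{2-b})$ for $b>2$. Now apply Kirchhoff's formula.

(ii) On the backward cone $\qq\lesssim\langle z'\rangle\lesssim\zz$. The $L^2(N_R)$ norm of $|x-y|^{-1}$ is $O(R^{3/2}\zz^{-1})$, because $|x-y|\approx\zz$ when $R\ll\zz$. Cauchy-Schwarz in the retarded integral gives \eqref{kirch}. The bound \eqref{conf} is the conformal energy estimate \cite[Section 6.3]{Ho}.

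(iii) We have $\adv f(z)=\frac1{4\pi}\int f(t+|y|,x+y)|y|^{-1}dy$, and the argument of $f$ has length comparable to $|z|+|y|$. This gives the bound. The commutation follows from Poincar\'e invariance, after approximating $f$ by $(1-\chi(|z|/R))f$.

(iv) Translations preserve the span of the $Z$, so we take $t_0=0$. There \eqref{frame} gives
\[
(r\pa_r+2)\,r\pa_rZ^Iv=\triangle_\HH Z^Iv+r^2Z^I\Box v=O(r^{-1+\eps}).
\]
Integrating from $r=1$ yields $r\pa_rZ^Iv=O(r^{-1+\eps})$. The same identity then bounds all $(r\pa_r)^jZ^Iv$ by induction. Hence $Z^Iv|_{t=0}\in\Sigma^{-1}$ for every $I$. Since $\Om_{0i}v=-x_i\pa_tv$ at $t=0$, we also have $\pa_tv\in\Sigma^{-2}$.
\end{proof}

For $G\in\cF$, the Poincar\'e lemma gives $dA^G=G$. Directly from \eqref{profile} we have $z\cdot A^G=0$ and $\pa\cdot A^G=0$, and the data of $A^G$ lie in $\Sigma^{-1}\times\Sigma^{-2}$. Thus $A^G$ is a free wave in $\cA^{-1}$.

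\subsection{The energy estimate}
Let $\|\psi\|_E=\|(\psi,\pa\psi)\|_{L^2(\mathbb R^3)}$.

\begin{lem}\label{energy}
Suppose that $|A|\le M$ and $|F|\le M\zz^{-3/4}\qq^{-3/4}$ on a slab $0\le t_1\le t\le t_2$, and that $\psi$ is Schwartz there. Let $N$ be the part of any backward light cone in the slab. Then, for $i=1,2$,
\[
\sup_{[t_1,t_2]}\|\psi\|_E+\|\psi\|_{L^2(N)}\le C(M)\Big(\|\psi(t_i)\|_E+\int_{t_1}^{t_2}\|P_A\psi\|_{L^2}\,dt\Big).
\]
\end{lem}

\begin{proof}
Put $\mathbf e=\frac12(\sum_\mu|D_\mu\psi|^2+|\psi|^2)$ and $\Pi_j=-\Re(\overline{D_0\psi}D_j\psi)$. Then $\mathbf e-|\Pi|\ge\frac12|\psi|^2$ and
\[
|\pa_t\mathbf e+\dv\Pi|\le C|F||\psi||D\psi|+|P_A\psi||D\psi|\le\tfrac14\qq^{-\frac32}|\psi|^2+CM^2\jt^{-\frac32}\mathbf e+|P_A\psi||D\psi| .
\]
We multiply by a ghost weight \cite{Al}, that is, a function $w(q)\approx1$ with $w'=\qq^{-3/2}$ if $i=1$ and $w'=-\qq^{-3/2}$ if $i=2$. This produces a bulk term of the good sign which is at least $\frac12\qq^{-3/2}|\psi|^2$. Gr\"onwall's inequality bounds both $\sup\int\mathbf e\,dx$ and $\iint\qq^{-3/2}|\psi|^2$. It therefore bounds the spacetime integral of the right hand side above. The divergence theorem inside the cone gives the estimate on $N$.
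\end{proof}

\subsection{Currents}
For a vector field $j$ on $\mathcal V$ put $\varrho=-\tau^3p\cdot j$. The tangential part of $j$ is the vector field $-\frac12\tau^{-2}(z\wedge j)^{\mu\nu}\Om_{\mu\nu}$, and the $\Om_{\mu\nu}$ are divergence free. Hence
\begin{equation}\label{cur}
j^\nu=\tau^{-3}\varrho\,p^\nu-\tau^{-1}p_\mu(z\wedge j)^{\mu\nu},\qquad
\pa_\tau\varrho=\tau^3\,\pa\cdot j+\tfrac12\tau\,\Om_{\mu\nu}(z\wedge j)^{\mu\nu}.
\end{equation}
For $\rho\in\cS(\HH)$ let $J^\flat=\chi(\tau)\tau^{-3}\rho(p)\,p$.

\begin{lem}\label{current}
Let $s\le-3$, $j\in\cM^s$, $z\wedge j\in\cM^s$ and $\pa\cdot j\in\cS$. Then $j-J^\flat\in\cM^{s-1}$ for some $\rho\in\cS(\HH)$, and $\rho=0$ if $s<-3$.
\end{lem}

\begin{proof}
By \eqref{cur}, $\pa_\tau\varrho\in\cM^{s+1}$. So $\varrho$ has a limit $\rho\in\cS(\HH)$ as $\tau\to\infty$, and $\varrho-\rho\in\cM^{s+2}$. Insert this in the first identity. If $s<-3$, then $\varrho\in\cM^{s+3}$ tends to zero.
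\end{proof}

For the current $J$ of any pair $(A,\phi)$ we have $\pa\cdot J=\Im(\phi\overline{P_A\phi})$ and
\begin{equation}\label{wedge}
(z\wedge J)_{\mu\nu}=\Im(\phi\,\overline{\Om_{\mu\nu}\phi})-(z\wedge A)_{\mu\nu}|\phi|^2,\qquad
(dJ)_{\mu\nu}=2\Im(D_\mu\phi\,\overline{D_\nu\phi})-F_{\mu\nu}|\phi|^2 .
\end{equation}
Thus $z\wedge J$ is as small as $J$, at the cost of one vector field. Writing $D_i=t^{-1}(tD_i+x_iD_0)-t^{-1}x_iD_0$, we also find on $\mathcal V$ that
\begin{equation}\label{dJ}
|dJ|\lesssim t^{-1}(1+t|A|)^2|\phi|_1^2+|F||\phi|^2 .
\end{equation}

\section{Existence and decay}
\subsection{Finite times}\label{finite}
We use the following result of Selberg-Tesfahun \cite[Section 2]{ST}. Let $k\ge0$, and let the data for $(\phi,\pa_t\phi,E,H)$ lie in $H^{k+1}\times H^k\times H^k\times H^k$ and satisfy the constraints. Then \eqref{mkg} has a unique global solution in the Lorenz gauge with $A_0=\pa_tA_0=0$ and $A_i\in\dot H^1$ initially, and $(\phi,\pa_t\phi,E,H)$ is a continuous curve in that space.

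For data in $\cC$ this gauge is admissible, by the Biot-Savart formula. Another admissible gauge, which we call \emph{standard}, is fixed by $A_0=0$ and $A_i=\int_0^1sx^jF_{ji}(0,sx)\,ds$ at $t=0$. Two admissible gauges differ by a free wave $d\psi\in\cA^{-1}$, so that $e^{i\psi}\in\cA^0$. The condition \eqref{crit} is therefore independent of the admissible gauge, and so is the condition
\begin{equation}\label{reg}
A\in\cA^{-1},\qquad\phi\in\cM^{-3/2}.
\end{equation}
We call a solution satisfying \eqref{reg} \emph{regular}.

Let $A^{\rm lin}$ be the free wave with the data of $A$. Each equation in \eqref{red} is linear in its own unknown. The first shows that $A-A^{\rm lin}$ stays in every $H^k$. The second then shows that $\phi$ is Schwartz on every slab $|t|\le T$, and hence so are $J$ and $A-A^{\rm lin}$. By the usual energy estimates for differences, $\phi$ and $A-A^{\rm lin}$ depend continuously, in the Schwartz topology of the slab, on the Lorenz gauge data in $\cS(\mathbb R^3)^2\times\Sigma^{-1}\times\Sigma^{-2}$. By compactness, bounded sets of data give bounded sets of solutions on each slab.

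\subsection{Decay near and outside the light cone}
Inside the cone, the next lemma is the observation of LeFloch-Ma used in \cite[Section 4.2]{Ch}. Outside we use a maximum principle.

\begin{lem}\label{gain}
Let $\psi$ be Schwartz on a slab $0\le t\le T$, with $|\psi|_2+\zz|(\Box-1)\psi|\le\zz^s\beta^m$. Then $|\psi|\le C(s,m)\zz^s\beta^{m+1}$.
\end{lem}

\begin{proof}
We may assume that $r\ge t/2$ and that $r\ge r_0$ is large, since otherwise $\beta\approx1$. Substituting $\pa_t=r^{-1}(r\pa_t+t\pa_r)-(t/r)\pa_r$ twice, we get
\[
\Big|\Big(1-\frac{t^2}{r^2}\Big)\pa_r^2\psi-\psi\Big|\lesssim|(\Box-1)\psi|+r^{-1}|\psi|_2\lesssim\zz^{s-1}\beta^m .
\]
If $r\le t$, then $|1-t^2/r^2|+\zz^{-1}\lesssim\beta$ and the claim follows.

For $r\ge t$, fix $t$ and let $\mathcal Q=(1-t^2/r^2)\pa_r^2-1$. We may take $\psi$ real. With $a=m+1-s$ and $K=K(s,m)$, we have $|\mathcal Q\psi|\le Kr^{-a}$. By the previous cases we also have $|\psi|\le Kr^{-a}$ at $r=\max(t,r_0)$. For $r_0$ large, $\mathcal Qr^{-a}\le-\frac12r^{-a}$. Hence $f=\pm\psi-2Kr^{-a}$ satisfies $\mathcal Qf\ge0$ and cannot have a positive interior maximum. It is nonpositive at the endpoint and has nonpositive upper limit at infinity. So $f\le0$.
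\end{proof}

\subsection{Improving the bounds}
\begin{prop}\label{main}
For each $k\ge50$ there are $\delta_k>0$ and $C=C(k)$ with the following property. Let $\cB\subset\cC$ be bounded, $M>0$, $0<\delta\le\delta_k$ and $T<\infty$. Suppose that a solution with data in $\cB$ satisfies, in the standard gauge,
\begin{equation}\label{hyp}
|A|_k\le M\zz^{-1+\delta},\qquad|F|\le M\zz^{-\frac34}\qq^{-\frac34},\qquad0\le t\le T .
\end{equation}
Then on the same slab
\begin{equation}\label{concl}
|\phi|_k\lesssim\zz^{-\frac32+C\delta},\qquad|A|_{k+1}\lesssim\zz^{-1+\eps},\qquad|F|\lesssim\zz^{-\frac78}\qq^{-\frac34}.
\end{equation}
The implicit constants depend on $k,\delta,\eps,M,\cB$, but not on $T$.
\end{prop}

\begin{proof}
In exponents, $C$ depends only on $k$, and $\delta_k$ is so small that $C\delta<\frac1{10}$ throughout. Put $E_j=\sum_{|I|\le j}\|Z^I\phi\|_E$.

\smallskip
\textit{Step 1: decay of the scalar field.} By \eqref{red}, $P_AZ^I\phi$ is a linear combination of the terms
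\begin{equation}\label{comm}
(\mathcal L_Z^{I_1}A)\cdot\pa Z^{I_2}\phi,\qquad Z^{I_1}(A\cdot A)\,Z^{I_2}\phi,\qquad|I_1|+|I_2|=|I|,\quad|I_1|\ge1 .
\end{equation}
For $|I|\le k$ this gives
\begin{equation}\label{comm2}
|P_AZ^I\phi|\lesssim\zz^{-1+\delta}\sum_{|I'|<|I|}\big(|Z^{I'}\phi|+|\pa Z^{I'}\phi|\big).
\end{equation}
By Lemma \ref{energy} and induction, $E_j\lesssim\jt^{j\delta}$ for $j\le k$. The embedding $H^2\subset L^\infty$ gives $|\phi|_{k-2}\lesssim\zz^{C\delta}$. Since $\zz|(\Box-1)Z^I\phi|\lesssim\zz^\delta|\phi|_{|I|+1}$, seven applications of Lemma \ref{gain} yield
\begin{equation}\label{weak}
|\phi|_{k-16}\lesssim\zz^{C\delta}\beta^7 .
\end{equation}

We now integrate along rays, as in Klainerman \cite{K}. Suppose that $j+2\le k$ and that $|\phi|_{j+2}\lesssim t^{C\delta}\tau^{-a}\beta^m$ on $\mathcal V$, with $a\in\{0,1\}$. For $l\le j$ let $Y_l$ be the sum of $|\Phi|+|D_\tau\Phi|$ over $\Phi=\tau^{3/2}Z^I\phi$ with $|I|\le l$, and let $Y_{-1}=0$. In \eqref{comm2} we express $\pa$ by \eqref{frame} and use $p^0/t=1/\tau$. Then \eqref{ode} gives, for such $\Phi$,
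\[
|(D_\tau^2+1)\Phi|\lesssim t^{C\delta}\big(\tau^{-1}Y_{l-1}+\tau^{-\frac12}|\phi|_{j+2}\big).
\]
The left side bounds the $\tau$-derivative of $(|\Phi|^2+|D_\tau\Phi|^2)^{1/2}$. At $\tau=1$ we have $Y_l\lesssim t^{C\delta}\beta^{m-1}$. Along a ray $\beta$ is constant and $t$ increases, so induction on $l$ gives $Y_l\lesssim t^{C\delta}\tau^{(1-a)/2}\beta^{m-1}$. That is,
\[
|\phi|_j\lesssim t^{C\delta}\tau^{-1-\frac a2}\beta^{m-1}.
\]
Starting from \eqref{weak}, we apply this with $a=0$ and then with $a=1$. Outside $\mathcal V$ we use \eqref{weak} directly. We obtain
\begin{equation}\label{dec}
|\phi|_{k-20}\lesssim\zz^{-\frac32+C\delta}\beta^3 .
\end{equation}

\smallskip
\textit{Step 2: two more orders of energy.} We claim that for $k\le j\le k+2$ there are functions $f_j$ with
\begin{equation}\label{ind}
|A|_j\lesssim\zz^{-1+\delta}+f_j,\qquad\|f_j\|_{L^2}\lesssim\jt^{\frac12+C\delta},\qquad\sum_{|I|\le j}\|P_AZ^I\phi\|_{L^2}\lesssim\jt^{-1+C\delta}.
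\end{equation}
By Lemma \ref{energy}, the last bound implies $E_j\lesssim\jt^{C\delta}$. The claim holds for $j=k$ with $f_k=0$.

Assume it for $j-1$. In each term of $Z^IJ$ with $|I|\le j-1$, at most one factor carries more than $k-21$ vector fields. We estimate the other factors by \eqref{hyp} and \eqref{dec}, and get
\[
\big\|\zz|J|_{j-1}\big\|_{L^2}\lesssim\jt^{-\frac12+C\delta}E_{j-1}+\jt^{-2+C\delta}\|f_{j-1}\|_{L^2}\lesssim\jt^{-\frac12+C\delta}.
\]
Split $Z^IA$ into a free wave, whose data are bounded in $\Sigma^{-1}\times\Sigma^{-2}$, and the solution of $-\Box v=Z^IJ$ with zero data. Lemma \ref{wave}(i) and \eqref{conf} control one more vector field on each part. This proves the first two bounds in \eqref{ind}.

Now consider \eqref{comm} with $|I|\le j$. If no factor $A$ carries more than $k$ vector fields, the term is $O(\jt^{-1+\delta}E_{j-1})$ in $L^2$. Otherwise the remaining factors carry at most one, and the term is $O((\zz^{-1+\delta}+f_j)|\phi|_2)$. Its $L^2$ norm is $O(\jt^{-1+C\delta})$ by the bound on $E_2$ and \eqref{dec}. This proves \eqref{ind}.

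\smallskip
\textit{Step 3: one more order for the potential.} By \eqref{ind} and Lemma \ref{energy}, the $L^2(N_R)$ norm of $|\phi|_{k+2}$ is $O(R^{C\delta})$. Moreover
\[
|J|_{k+1}\lesssim\zz^{-\frac32+C\delta}|\phi|_{k+2}+\zz^{-3+C\delta}|A|_{k+1}.
\]
By \eqref{kirch}, the first term contributes $O(\zz^{-1+\delta'})$ to $|A|_{k+1}$, with $\delta'=C\delta$. Let $K$ be the supremum of $\zz^{1-\delta'}|A|_{k+1}$ over the slab, which is finite. The second term is $O(K\zz^{-7/2})$, so \eqref{kirch} gives
\[
\zz^{1-\delta'}|A|_{k+1}\lesssim1+K\zz^{-\delta'}.
\]
The last term can be absorbed outside a fixed ball. Inside that ball we use Section \ref{finite}. Hence $K\lesssim1$. We have shown that \eqref{hyp} for $(k,\delta)$ implies \eqref{hyp} for $(k+1,C\delta)$, with a new constant $M$.

\smallskip
\textit{Step 4: removing the loss.} We apply this implication $23$ times and then use Step 1. This gives \eqref{dec} for $|\phi|_{k+3}$, and by \eqref{wedge},
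\[
|J|_{k+2}+|z\wedge J|_{k+2}\lesssim\zz^{-3+C\delta}\beta^6 .
\]
Let $j=\mathcal L_Z^IJ$ with $|I|\le k+1$. It is divergence free. Since $\mathcal L_Zz$ is a constant vector, $|z\wedge j|_1\lesssim|z\wedge J|_{k+2}+|J|_{k+1}$. In \eqref{cur} we therefore have $|\varrho|\lesssim\beta^7$ at $\tau=1$ and $|\pa_\tau\varrho|\lesssim\tau^{-2+C\delta}\beta^7$. So $|\varrho|\lesssim\beta^7$, and the first identity in \eqref{cur} gives $|j|\lesssim\zz^{-3}$ on $\mathcal V$. The same bound is immediate outside $\mathcal V$. Thus $|J|_{k+1}\lesssim\zz^{-3}$, and Lemma \ref{wave} gives $|A|_{k+1}\lesssim\zz^{-1+\eps}$.

Finally, $|dJ|\lesssim\zz^{-4+C\delta}$ by \eqref{dJ} and \eqref{dec}. The field $F$ solves $-\Box F=dJ$ with data in $\Sigma^{-2}\times\Sigma^{-3}$. By Lemma \ref{wave}, $|F|\lesssim\zz^{-1+\eps}\qq^{-1+C\delta}$, which implies the last bound in \eqref{concl}.
\end{proof}

\subsection{Bootstrap argument}
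We set $\delta_0=\delta_{50}$.

\begin{prop}\label{stab}
A solution with data in $\cC$ is regular if and only if it satisfies \eqref{crit}. Suppose that $c_n\to c$ in $\cC$ and that the solution with data $c$ is regular. Then for large $n$ the solutions with data $c_n$ are regular, and in the standard gauge they are bounded in $\cA^{-1}\times\cM^{-3/2}$.
\end{prop}

\begin{proof}
Assume \eqref{crit}. By Proposition \ref{main} and induction on $k$, \eqref{hyp} holds on $\{t\ge0\}$ for all $k$ and all $\delta>0$. So $A\in\cA^{-1}$ and $\phi\in\cA^{-3/2}$. Repeated use of Lemma \ref{gain} gives $\phi\in\cM^{-3/2}$. All bounds are uniform for fixed $M$ and data in a bounded set. Conversely, a regular solution has $|dJ|\lesssim\zz^{-4+\eps}$ by \eqref{dJ}, and the bound on $F$ follows as in Step 4.

For the second statement, choose $M$ so that the solution with data $c$ satisfies \eqref{crit} with $M/4$. Apply Proposition \ref{main} with $k=50$, $\eps=\delta_0/2$, this $M$, and $\cB=\{c_n\}$. The bounds \eqref{concl} improve on \eqref{hyp} by a power of $\zz$. Hence there is $T_0$, independent of $n$ and $T$, such that \eqref{hyp} on $[0,T]$ implies \eqref{hyp} with $M/2$ on $[T_0,T]$. By Section \ref{finite} and Lemma \ref{wave}(i), for large $n$ the bound with $M/2$ also holds on $[0,T_0]$. The best constant in \eqref{hyp} is continuous in $T$, since the weighted quantities vanish at spatial infinity on each slab. It therefore never exceeds $M/2$, and the first part applies.
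\end{proof}

\section{Asymptotics}\label{S4}
We show that a solution is regular exactly when it scatters in the future. Together with Proposition \ref{stab}, this proves Theorem \ref{T1}. One direction is immediate: under \eqref{scat} the gauge is admissible by Lemma \ref{wave}(iii) and (iv), and \eqref{reg} holds. Now let $(A,\phi)$ be regular.

\subsection{The gauge potential}
By \eqref{wedge} and Lemma \ref{current}, $J-J^\flat\in\cM^{-4}$ for some $\rho\in\cS(\HH)$. Define $W$ from this $\rho$ as in \eqref{defW}. It is a convolution on $\HH$, so all $\Om^IW$ are bounded.

By Lemma \ref{wave}, $A-\adv J$ is a free wave with vanishing divergence and with data in $\Sigma^{-1}\times\Sigma^{-2}$. Hence $G=d(A-\adv J)$ belongs to $\cF$, and $A-\adv J-A^G$ is closed. After passing to another admissible gauge we have $A=A^G+\adv J$. In particular $A$ belongs to the class
\begin{equation}\label{class}
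\mathcal P=A^G+\adv J^\flat+\cA^{-2}.
\end{equation}

In the region $\tau\ge2$, which contains the future of each of its points, $J^\flat$ is a superposition of point charges $\rho(p')dp'$ moving on the rays through $p'$. The point $\tau p$ is at distance $\tau\sinh d(p,p')$ from such a charge in its rest frame. Hence
\[
\adv J^\flat(\tau p)=\frac1{4\pi\tau}\int_\HH\frac{p'\rho(p')}{\sinh d(p,p')}\,dp',\qquad\tau\ge2 .
\]
Since $p\cdot p'=-\cosh d(p,p')$ and $p\cdot A^G=0$, we conclude that
\begin{equation}\label{Atau}
p\cdot A+\tau^{-1}W\in\cT^{-2}\qquad\text{for every }A\in\mathcal P .
\end{equation}

\subsection{The scalar field}
Put
\begin{equation}\label{theta}
\theta(\tau,p)=-\int_1^\tau p\cdot A(\sigma p)\,d\sigma\in\cT^0 ,
\end{equation}
so that $D_\tau=e^{i\theta}\pa_\tau e^{-i\theta}$. By \eqref{ode}, $\Psi=e^{-i\theta}\tau^{3/2}\phi$ solves $(\pa_\tau^2+1)\Psi=g$ with $g\in\cM^{-2}$. Therefore
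\[
\Psi=e^{i\tau}b_++e^{-i\tau}b_-+\int_\tau^\infty\sin(\sigma-\tau)\,g\,d\sigma ,
\]
where $b_\pm\in\cS(\HH)$ and the integral is in $\cM^{-1}$. By \eqref{Atau}, $\theta-W\ln\tau-\theta_\infty\in\cT^{-1}$ for some $\theta_\infty(p)\in\cT^0$. With $a_\pm=e^{i\theta_\infty}b_\pm$ we get
\begin{equation}\label{exp}
\phi-\chi(\tau)\tau^{-\frac32}e^{iW\ln\tau}(e^{i\tau}a_++e^{-i\tau}a_-)\in\cM^{-5/2}.
\end{equation}
The correction $W\ln\tau$ comes from parallel transport, so it has the same sign in both modes.

Whenever \eqref{exp} holds and $A\in\cA^{-1}$, the first identity in \eqref{frame} gives, modulo $\cM^{-4}$,
\begin{equation}\label{Jlead}
J\equiv-p\,\Im(\phi\,\overline{\pa_\tau\phi})\equiv\chi(\tau)\tau^{-3}\big(|a_+|^2-|a_-|^2\big)\,p .
\end{equation}
Hence $\rho=|a_+|^2-|a_-|^2$, and \eqref{scat} holds.

The scattering data are unique. Indeed $G=F-d\adv J$ and $\rho$ are gauge invariant. They determine $W$ and $A$, hence the gauge, and then $\phi$ determines $a_\pm$. This completes the proof of Theorem \ref{T1}. The argument also shows that solutions bounded in $\cA^{-1}\times\cM^{-3/2}$ have scattering data bounded in $\cD$.

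\section{Scattering from infinity}
Fix $\mathbf d=(a_+,a_-,G)\in\cD$, and define $\phi^\flat$, $J^\flat$ and $\mathcal P$ from it. All estimates in this section are uniform for $\mathbf d$ in a bounded set.

\subsection{The scalar field in a given potential}
\begin{lem}\label{formal}
Let $A\in\cA^{-1}$ be real and $s<-\frac32$.
\begin{enumerate}
\item[(i)] For $g\in\cM^{s-1}$ there is $\psi\in\cM^s$ with $P_A\psi-g\in\cS$.
\item[(ii)] If $\psi\in\cM^{s'}$ for some $s'<-\frac32$ and $P_A\psi\in\cM^{s-1}$, then $\psi\in\cM^s$.
\end{enumerate}
\end{lem}

\begin{proof}
With $\theta$ as in \eqref{theta}, set
\[
Kg=-\chi(\tau)\tau^{-\frac32}e^{i\theta}\int_\tau^\infty\sin(\sigma-\tau)\,\sigma^{\frac32}(e^{-i\theta}g)(\sigma p)\,d\sigma .
\]
Then $K$ maps $\cM^{s-1}$ to $\cM^s$, and $P_AKg-g\in\cM^{s-2}$ by \eqref{ode}. Iteration and Borel summation give (i).

For (ii) put $g=P_A\psi-\tau^{-2}(\triangle_A+\frac34)\psi$. A solution of $(D_\tau^2+1)\Phi=0$ that tends to zero along a ray vanishes on it. So \eqref{ode} gives $\chi(\tau)\psi=Kg$, and $\psi\in\cM^{\max(s,s'-1)}$. We repeat this until we reach $s$.
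\end{proof}

\subsection{Approximate solutions to all orders}
Let $A\in\mathcal P$. By \eqref{ode} and \eqref{Atau}, $P_A\phi^\flat\in\cM^{-7/2}$. Lemma \ref{formal} provides $\phi[A]\in\phi^\flat+\cM^{-5/2}$, unique modulo $\cS$, with $P_A\phi[A]\in\cS$. Let $J[A]$ be the current of $(A,\phi[A])$. Then $\pa\cdot J[A]\in\cS$, and $J[A]-J^\flat\in\cM^{-4}$ by \eqref{Jlead}. Therefore
\[
\Gamma A=A^G+\adv J[A]
\]
defines a map from $\mathcal P$ to $\mathcal P$, modulo $\cS$.

\begin{lem}\label{contr}
If $A,A'\in\mathcal P$ and $A-A'\in\cA^s$ with $s\le-2$, then $\phi[A]-\phi[A']\in\cM^{s-1/2}$ and $\Gamma A-\Gamma A'\in\cA^{s-1}$.
\end{lem}

\begin{proof}
The operator $P_A-P_{A'}$ has order one and coefficients in $\cA^s$. Hence $P_A(\phi[A]-\phi[A'])\in\cM^{s-3/2}$, and the first claim follows from Lemma \ref{formal}(ii). Let $j=J[A]-J[A']$. By the first claim and \eqref{wedge}, both $j$ and $z\wedge j$ are in $\cM^{s-2}$. Lemma \ref{current} improves this to $j\in\cM^{s-3}$. So $\adv j\in\cA^{s-1}$.
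\end{proof}

Put $A^{(0)}=A^G+\adv J^\flat$ and $A^{(n+1)}=\Gamma A^{(n)}$. Then $A^{(n+1)}-A^{(n)}\in\cA^{-2-n}$. Borel summation gives $A\in\mathcal P$ with $A-A^{(n)}\in\cA^{-2-n}$ for all $n$. By Lemma \ref{contr}, $\Gamma A-A\in\cS$. With $\phi=\phi[A]$ it follows that
\[
\Box A+J[A]\in\cS,\qquad\pa\cdot A\in\cS,\qquad P_A\phi\in\cS .
\]
So $(A,\phi)$ solves \eqref{red} up to a Schwartz error.

Since $dJ^\flat\in\cM^{-4}$, we have $F-G\in\cA^{-2}$. By Lemma \ref{wave}(i), $A$ then satisfies the hypothesis of Lemma \ref{energy}. The explicit form of $\phi^\flat$ also gives a bound with no loss:
\begin{equation}\label{sharp}
|\phi|+|D\phi|\lesssim\zz^{-\frac32}.
\end{equation}

\subsection{Backward energy estimate}
We look for an exact solution $(A+v,\phi+w)$ of \eqref{red}. For $U=(v,w)$ the system reads $LU=\mathbf f+\mathcal N(U)$, where $\mathbf f\in\cS$ and
\[
LU=\Big(\Box v+\Im(w\overline{D\phi}+\phi\overline{Dw})-|\phi|^2v,\ \ P_Aw-i(\pa\cdot A)w+2iv\cdot D\phi\Big).
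\]
The term $\mathcal N$ is a sum of quadratic and cubic expressions in $(U,\pa U)$. The coefficients of $L$ and $\mathcal N$ are bounded with all their derivatives. On $\mathbb R^3$ we use the norms
\[
\|f\|_{(k)}=\|f\|_{H^k}+\|\langle x\rangle^kf\|_{L^2}\approx\sum_{|\alpha|+|\alpha'|\le k}\|x^\alpha\pa_x^{\alpha'}f\|_{L^2},\qquad X_k(t)=\|(U,\pa U)(t)\|_{(k)} .
\]

\begin{lem}\label{back}
For each $k$ there is $N_k$ such that, if $t\ge1$ and $U$ is Schwartz on $[t,\infty)\times\mathbb R^3$,
\[
X_k(t)\lesssim\int_t^\infty s^{N_k}\|LU(s)\|_{(k)}\,ds .
\]
\end{lem}

\begin{proof}
Let $y(t)=t^{1/2}\|w\|_E+t\|\pa v\|_{L^2}+\|v\|_{L^2}$. We estimate the three terms backward in time, by Lemma \ref{energy}, by the energy estimate for $\Box$, and by integrating $\pa_tv$. In view of \eqref{sharp},
\[
y(t)\le C_0\int_t^\infty\big(s^{-1}y(s)+s\|LU(s)\|_{L^2}\big)ds .
\]
The constant $C_0$ may be large. But $y$ decays faster than any power, so Gr\"onwall's inequality gives
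\[
y(t)\le C_0\int_t^\infty(s/t)^{C_0}s\|LU(s)\|_{L^2}\,ds .
\]
This is the case $k=0$. For $|\alpha|+|\alpha'|=k$ we have $\|[L,x^\alpha\pa_x^{\alpha'}]U\|_{L^2}\lesssim X_{k-1}$, and the general case follows by induction.
\end{proof}

As long as $X_2\le1$, the Moser estimates give $\|\mathcal N(U)\|_{(k)}\lesssim X_2X_k$. Hence
\begin{equation}\label{nonlin}
X_k(t)\lesssim\int_t^\infty s^{N_k}\big(\|\mathbf f(s)\|_{(k)}+X_2(s)X_k(s)\big)ds .
\end{equation}

\subsection{Existence}
Replace $\mathbf f$ by $(1-\chi(t/n))\mathbf f$, and solve this semilinear system backward with $U=0$ for $t\ge2n$. Assume that $X_2(s)\le s^{-N_2-2}$ for $s\ge t$. Then \eqref{nonlin} and Gr\"onwall's inequality give $X_2(t)\le C_at^{-a}$ for every $a$, uniformly in $n$. This improves the assumption for $t\ge T$, where $T$ is independent of $n$. So the solution exists on $[T,\infty)$.

Now $s^{N_k}X_2$ is integrable for each $k$, and \eqref{nonlin} shows that every $X_k$ decays faster than any power, uniformly in $n$. Higher time derivatives are bounded through the equations. A subsequence converges to a solution $U$ of $LU=\mathbf f+\mathcal N(U)$ which is Schwartz on $\{t\ge T\}$.

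We rename $(A+v,\phi+w)$ as $(A,\phi)$. It solves \eqref{red}, so $\lambda=\pa\cdot A$ satisfies $\Box\lambda=|\phi|^2\lambda$. Since $\lambda$ is Schwartz, the argument of Lemma \ref{back} with $y=t\|\pa\lambda\|_{L^2}+\|\lambda\|_{L^2}$ gives $\lambda=0$. Thus $(A,\phi)$ solves \eqref{mkg} for $t\ge T$.

By Lemma \ref{wave}(iv), the data of $A$ at $t=T$ are in $\Sigma^{-1}\times\Sigma^{-2}$. By Section \ref{finite}, the solution extends to all times, has Cauchy data in $\cC$, and satisfies the first two conditions in \eqref{scat}. Finally, $A-A^G-\adv J$ is a free wave which is Schwartz for $t\ge T$. It vanishes by conservation of energy. So the solution scatters to $\mathbf d$.

\subsection{Uniqueness}
Suppose that $(A,\phi)$ and $(A',\phi')$ both satisfy \eqref{scat} for $\mathbf d$. By \eqref{Jlead}, $A$ and $A'$ lie in $\mathcal P$. Modulo $\cS$ they are fixed by $\Gamma$, with $\phi=\phi[A]$ and $\phi'=\phi[A']$. Iterating Lemma \ref{contr} shows that $U=(A'-A,\phi'-\phi)$ is Schwartz. We linearize at $(A,\phi)$ and use \eqref{nonlin} with $\mathbf f=0$ and $k=2$. This gives $U=0$ for large $t$, hence for all $t$.

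\subsection{The wave operators and the scattering operator}
\begin{proof}[End of the proof of Theorem \ref{T2}]
We have shown that $\cW_+\colon\cD\to\cC_+$ is a bijection. Let $\mathbf d_n\to\mathbf d$. The corresponding solutions satisfy \eqref{scat} with uniform bounds, and their Cauchy data are bounded in $\cC$. Any subsequence therefore has a further subsequence along which the solutions converge in $C^\infty_{\rm loc}$ and the data converge in $\cC$. The bounds pass to the limit, and so does $\adv J$, by dominated convergence. The limit scatters to $\mathbf d$. By uniqueness, $\cW_+\mathbf d_n\to\cW_+\mathbf d$.

Conversely, suppose that $\cW_+\mathbf d_n\to\cW_+\mathbf d$. By Proposition \ref{stab} and Section \ref{S4}, the sequence $\mathbf d_n$ is bounded, hence relatively compact. Since $\cW_+$ is continuous and injective, the only possible limit point is $\mathbf d$.
\end{proof}

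\begin{proof}[Proof of Corollary \ref{T3}]
The reflection is a homeomorphism of $\cC$, so the first statement follows from Theorems \ref{T1} and \ref{T2}. The solution $(A^G,0)$ scatters to $(0,0,G)$ in both directions. Charge conjugation $(A,\phi)\mapsto(-A,\bar\phi)$ acts on scattering data by $(a_+,a_-,G)\mapsto(\overline{a_-},\overline{a_+},-G)$, and so it fixes $(a,\bar a,0)$. By uniqueness, the solution with these data in either time direction has $F=0$. In the standard gauge $A=0$, so \eqref{crit} holds in both directions. Thus all these states lie in the open sets $\cD^\inn$ and $\cD^\out$.
\end{proof}

\section{The radiation field}\label{S6}
In this section we prove Theorem \ref{T4}. The solution scatters in both directions. Hence $J(z)$ and $J(-z)$ belong to $\cM^{-3}$, and
\begin{equation}\label{inout}
F=G^\inn+d\ret J=G^\out+d\adv J .
\end{equation}
Each equality holds on a half space by definition, and then everywhere by uniqueness for the wave equation.

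\subsection{Null plane integrals}
Define
\[
R[j](u,\om)=\frac1{4\pi}\int_{\mathbb R^3}j(u+y\cdot\om,y)\,dy,\qquad R=R[J].
\]
On any region $|t|\le r+C$ we have $\beta\lesssim\zz^{-1/2}$ in both time directions, so $J$ and its derivatives decay rapidly there. For fixed $u$, one such region contains both the plane $t-x\cdot\om=u$ and the backward light cones from all the points $(u+r,r\om)$. So $R$ is smooth, and
\[
r\ret J(u+r,r\om)=\frac1{4\pi}\int J(u+r-|r\om-y|,y)\,\frac{r\,dy}{|r\om-y|}\longrightarrow R(u,\om)\qquad(r\to\infty).
\]
The same holds for $\pa J$. Also $R[\pa_tJ]=\pa_uR$ and $R[e^i\pa_iJ]=0$. By \eqref{inout}, the limit $\cE$ exists and
\begin{equation}\label{ER}
\cE=\pa_u(e^iR_i).
\end{equation}
Replacing $J(z)$ by $J(-z)$ replaces $R(u)$ by $R(-u)$. It therefore suffices to study $u\to+\infty$.

For $u\ge1$ the plane misses the past light cone and lies in $\{|z|\gtrsim u\}$. Up to an error which is $O(u^{-\infty})$ with all derivatives, only $\chi(\tau)J$ contributes to $R$. Since $t-x\cdot\om=\tau\nu$, for $j$ supported in $\mathcal V$ we have
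\begin{equation}\label{Rformula}
4\pi R[j]=\int_\HH\big(\tau^3j(\tau p)\big)\Big|_{\tau=u/\nu}\,\frac{dp}\nu,\qquad\frac1{2p^0}\le\nu\le2p^0 .
\end{equation}
The boost $B=\om^i(t\pa_i+x_i\pa_t)$ satisfies $B(t-x\cdot\om)=-(t-x\cdot\om)$. Integration by parts gives $(u\pa_u+1)R[j]=-R[Bj]$. Consequently, uniformly in $\om$,
\begin{equation}\label{Rsym}
j\in\cM^s\quad\Longrightarrow\quad|(u\pa_u)^kR[\chi(\tau)j]|\lesssim u^{s+3+\eps}\quad\text{for all }k\text{ and }u\ge1 .
\end{equation}

\subsection{Memory}
By \eqref{Rformula}, $4\pi R[J^\flat]=\int\rho^\out p\,\nu^{-1}dp+O(u^{-\infty})$. Since $J-J^\flat\in\cM^{-4}$, \eqref{Rsym} shows that $e^iR_i\to\mathsf M^\out$ as $u\to+\infty$. By reflection, $e^iR_i\to\mathsf M^\inn$ as $u\to-\infty$. It also shows that
\begin{equation}\label{Rdec}
|\pa_u^kR|\lesssim\langle u\rangle^{-1-k+\eps},\qquad k\ge1 .
\end{equation}
With \eqref{ER}, this proves \eqref{memory}.

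The kernel of $\ret-\adv$ is $-\frac1{8\pi^2}\int_{\mathbb S^2}\delta'(t-x\cdot\om)\,d\om$. Approximating $J$ by compactly supported cutoffs, we obtain
\[
\ret J-\adv J=-\frac1{2\pi}\int_{\mathbb S^2}(\pa_uR)(t-x\cdot\om,\om)\,d\om .
\]
By \eqref{inout} and \eqref{Rdec}, $|\pa^\alpha(G^\out-G^\inn)|\lesssim\langle|t|-r\rangle^{-3-|\alpha|+\eps}$ for $|t|>r$. So if $G^\inn$ is short range with exponent $\gamma$, then so is $G^\out$. We assume this in the next two subsections.

\subsection{The current to second order}
We use the gauge \eqref{scat} and drop the superscript ``out''. Let $\nabla$ and $\dv$ be the gradient and divergence on $\HH$. Let $\mathbf A(\tau)$ be the pullback of $A$ under $p\mapsto\tau p$, regarded as a vector field on $\HH$. It has three parts, according to \eqref{class}.
\begin{itemize}
\item The part coming from $\adv J^\flat$ is independent of $\tau\ge2$.
\item The part coming from $\cA^{-2}$ is in $\cT^{-1}$.
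\item Since $p\cdot A^G=0$, the part coming from $A^G$ has $\tau$-derivative $\tau G(p,\cdot)$. This is in $\cT^{-1-\gamma}$, because $G$ is short range and $t-r\ge\tau/(2p^0)$.
\end{itemize}
Hence $\mathbf A-\mathbf A_\infty\in\cT^{-\gamma}$ for some $\mathbf A_\infty(p)\in\cT^0$.

Write $\phi=\tau^{-3/2}e^{iW\ln\tau}\Psi$, so that $\Psi-e^{i\tau}a_+-e^{-i\tau}a_-\in\cM^{-1}$. The current and its conservation law become
\[
\tau^3J=\varrho\,p+\tau^{-1}Y,\qquad Y=\Im(\Psi\overline{\nabla\Psi})-|\Psi|^2(\mathbf A+\ln\tau\,\nabla W),\qquad\pa_\tau\varrho=-\tau^{-2}\dv Y .
\]
Inserting the expansions of $\Psi$ and $\mathbf A$, we find
\[
Y\equiv Y_0+Y_1\ln\tau+Y_{\rm osc}\mod\cM^{-\gamma},\qquad Y_1=-\eta\nabla W .
\]
Here $Y_0$ is a Schwartz vector field on $\HH$, and $Y_{\rm osc}$ is a finite sum of terms $e^{\pm2i\tau}(\ln\tau)^lc(p)$ with $l\le1$ and $c$ Schwartz. We integrate the equation for $\varrho$ from infinity. After one integration by parts, the contribution of $Y_{\rm osc}$ is in $\cM^{-2}$. Thus
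\[
\varrho\equiv\rho+\tau^{-1}\big(\dv Y_0+(1+\ln\tau)\dv Y_1\big)\mod\cM^{-1-\gamma}.
\]

\subsection{The tails}
We insert these expansions in \eqref{Rformula}. By \eqref{Rsym}, the remainders contribute $O(u^{-1-\gamma+\eps})$, also after applying $u\pa_u$. The terms of $Y_{\rm osc}$ give integrals with phase $\pm2u/\nu$. Since $|\nabla\nu|=\nu$, this phase has no critical point. The derivatives of $\nu^{\pm1}$ grow at most polynomially in $p^0$, so integration by parts shows that these integrals are $O(u^{-\infty})$ with all derivatives. In the remaining terms we may replace $\chi(\tau)$ by $1$, with an error of the same kind.

Put $f=e_ip^i$, so that $h=f/\nu$ and $e_iY^i=\nabla f\cdot Y$. Using $\tau\nu=u$, we are left with
\[
4\pi e^iR_i=\int_\HH\rho h\,dp+\frac1u\int_\HH\Big(\dv(fY_0)+\ln\frac u\nu\,\dv(fY_1)+f\dv Y_1\Big)dp+O(u^{-1-\gamma+\eps}).
\]
The terms containing $Y_0$ and $\ln u$ integrate to zero. After integration by parts, the second integral equals
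\begin{equation}\label{Tgrad}
\int_\HH Y_1\cdot\Big(\frac f\nu\nabla\nu-\nabla f\Big)dp=\int_\HH\eta\,\nabla W\cdot\nu\nabla h\,dp .
\end{equation}
Now $\nabla_p\coth d(p,p')=(p'+(p\cdot p')p)/\sinh^3d(p,p')$. Extend $h$ off $\HH$ as a function homogeneous of degree zero. Its derivative at $p$ in the direction $p$ vanishes, and $\nu(p)$ times its derivative in the direction $p'$ is $\nu(p')(h(p')-h(p))$. So \eqref{Tgrad} equals $4\pi\mathsf T$. We have proved that
\[
e^iR_i=\mathsf M^\out+\mathsf T^\out u^{-1}+O(u^{-1-\gamma+\eps}),\qquad u\to+\infty ,
\]
and that this expansion may be differentiated. By reflection, $e^iR_i=\mathsf M^\inn+\mathsf T^\inn|u|^{-1}+O(|u|^{-1-\gamma+\eps})$ as $u\to-\infty$. Then \eqref{ER} gives \eqref{tails}. Formula \eqref{soft} follows from \eqref{memory}, \eqref{tails} and
\[
\int_1^\infty(e^{\pm i\xi u}-1)\,u^{-2}du=\mp i\xi\ln|\xi|+O(|\xi|).
\]

\subsection{Nonvanishing of the tails}
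The coefficient $\mathsf T$ is a continuous real polynomial of degree four in $(a_+,a_-)$. If it is not identically zero, it is therefore nonzero on an open dense set. We give one example.

Take $p_\pm=(\cosh1,\pm e\sinh1)$. Let $|a_\pm|^2$ be bump functions of integral one, radial about $p_\pm$ and of small radius. We first show that the interaction of each bump with itself vanishes. The identities
\[
\triangle_\HH f=3f,\qquad\triangle_\HH\nu=3\nu,\qquad|\nabla\nu|^2=\nu^2,\qquad\nabla f\cdot\nabla\nu=f\nu
\]
give $\dv(\nu\nabla h)=0$. For a single radial bump, $\eta\nabla W$ is the gradient of a compactly supported radial function, so \eqref{Tgrad} is zero. Only the two cross terms in \eqref{MT} remain. As the radius tends to zero, their sum tends to
\[
\frac{2\cosh1\,\big(h(p_+)-h(p_-)\big)}{16\pi^2\sinh^32}=\frac{\sinh1}{4\pi^2\sinh^32}\ne0 .
\]
Hence $\{\mathsf T\ne0\}$ is open and dense in $\cD$. Since $\mathbf S$ is a homeomorphism between open sets, $\mathsf T^\inn\mathsf T^\out\ne0$ on an open dense subset of $\cD^\inn$.

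Finally, the electric and magnetic data of any $G\in\cF$ are curls of potentials in $\Sigma^{-1}$. Cutting these potentials off at a large radius shows that fields with compactly supported data are dense in $\cF$. Such fields are short range by Huygens' principle. This completes the proof of Theorem \ref{T4}.\qed

\end{document}
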